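\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\me}{\mathrm e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\ent}{\mathrm h}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Ind}{\mathrm{Ind}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
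\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Eigenfunction Distribution of Random Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the closed hyperbolic surface obtained by filling in the cusps of a uniformly random cover of degree $N$ of a fixed noncompact hyperbolic surface of finite area. Random Belyi surfaces are an example. Fix a compact subset of $(1/4,\infty)$ that avoids the eigenvalues of the base. We prove that, with probability tending to one, every normalized Laplace eigenfunction with eigenvalue in this set is close, when seen from a random point, to a constant multiple $\sigma\in[0,1]$ of Berry's Gaussian random wave. More generally, any finite orthonormal family of approximate eigenfunctions is asymptotically jointly Gaussian. For these surfaces, Berry's conjecture in the large genus limit is thereby reduced to the uniform integrability of the squared eigenfunctions, which we do not prove. As an unconditional consequence, the $L^p$ norms of all these eigenfunctions are asymptotically at least the Gaussian ones for $p>2$.
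\end{abstract}

\section{Introduction}

The eigenvectors of a large random matrix are expected to look like Gaussian vectors, whatever the details of the model. For Wigner matrices this was proved by Knowles and Yin \cite{KY} and by Tao and Vu \cite{TV} under moment matching conditions, and by Bourgade and Yau \cite{BY} without them; see \cite{BL} for recent quantitative results. Random matrices serve here as a model for a much more rigid object, the Laplacian of a manifold with chaotic geodesic flow. For its eigenfunctions the corresponding prediction is Berry's random wave conjecture \cite{Be}.

The step from Wigner matrices to local operators has been taken for graphs. Backhausz and Szegedy \cite{BS} proved that every approximate eigenvector of a random regular graph is locally a Gaussian wave, with some variance $\sigma^2\in[0,1]$. Dembo and McKenzie \cite{DM} extended their entropy method to trees of finite cone type, for processes with the covariance induced by the Green function. The variance was shown to be one at the spectral edge in \cite{HHY}. Bulk eigenvalue universality for regular graphs of fixed degree was recently established in \cite{OA,HHW}, and the method of \cite{BS} is an ingredient of \cite{HHW}.

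Much less is known for manifolds. Abert, Bergeron and Le Masson \cite{ABL} formulated Berry's conjecture at a fixed eigenvalue, for hyperbolic surfaces of growing area: an eigenfunction seen from a random point should converge to the Gaussian wave on the hyperbolic plane. Results in this regime include quantum ergodicity \cite{LS}, upper bounds on $L^p$ norms \cite{GLST}, and nearly optimal spectral gaps \cite{HM}. Gaussian statistics are known for random superpositions of many eigenfunctions, and for certain eigenfunctions of the flat torus \cite{Bou}. To our knowledge, no such theorem has been available for individual eigenfunctions of hyperbolic surfaces.

In this paper we prove one. For a natural model of random closed hyperbolic surfaces, we show that the only possible local limits of eigenfunctions are multiples of the Gaussian wave. The result holds simultaneously for all eigenfunctions in the given range of eigenvalues, and for all linear combinations of eigenfunctions in a short spectral window. It is the counterpart for the Laplace--Beltrami operator of the theorem of \cite{BS}. As in \cite{BS}, it leaves open the possibility that part of the $L^2$ mass sits on a set of vanishing relative area.

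\subsection{Setup}

Let $\HH$ be the upper half-plane, with base point $o=\ii$, boundary $\partial$, and group of orientation-preserving isometries $G=\mathrm{PSL}_2(\R)$. The Laplacian $\Delta$ is taken to be nonnegative. We fix a noncompact surface $X=\Gamma\backslash\HH$ of finite area, where $\Gamma\subset G$ is discrete and torsion-free. Then $\Gamma$ is a free group of rank at least two, and the $L^2$ eigenvalues of $X$ form a discrete set.

Choose a uniformly random right action of $\Gamma$ on $[N]=\{1,\dots,N\}$. In other words, the free generators act by independent uniform permutations. The associated cover of $X$ is
\[
X_N:=([N]\times\HH)/\!\sim\,,\qquad (i\gamma,z)\sim(i,\gamma z)\,.
\]
Adding one point at each cusp of $X_N$ gives a closed Riemann surface $\bar X_N$. With probability tending to one it is connected and its genus is of order $N$ (see Section \ref{sec:closed}). We equip it with the hyperbolic metric in its conformal class. If $X$ is the thrice-punctured sphere then $\bar X_N$ is a random Belyi surface, glued from $N$ black and $N$ white triangles. This is the two-coloured version of the model of Brooks and Makover \cite{BM}.

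Functions on surfaces are real-valued. Their norms $\|\cdot\|_p$ and inner products refer to the area measure normalized to have mass one.

\begin{definition}[Local law of a function]
Let $\Sigma$ be a hyperbolic surface of finite area and $u:\Sigma\to\R^k$ a smooth function. A uniformly random unit tangent vector of $\Sigma$ determines an orientation-preserving local isometry $\iota:\HH\to\Sigma$, which sends a fixed unit vector at $o$ to it. We denote by $\cL(u)$ the law of $u\circ\iota$ in $\Omega:=C^\infty(\HH;\R^k)$.
\end{definition}

We fix a metric $\mathrm{dist}$ for the weak convergence of probability measures on $\Omega$.

\begin{definition}[Gaussian wave]
For $\lambda>1/4$ let $\varphi_\lambda(z,z')$ be the spherical function, that is, the unique $G$-invariant kernel with $\Delta_z\varphi_\lambda=\lambda\varphi_\lambda$ and $\varphi_\lambda(z,z)=1$. The \emph{Gaussian wave} $\Psi_\lambda$ is the centred Gaussian field on $\HH$ with covariance $\varphi_\lambda$.
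\end{definition}

\subsection{Results}

Our main result concerns single eigenfunctions.

\begin{theorem}[Gaussianity of eigenfunctions]\label{t1}
Let $J\subset(1/4,\infty)$ be a compact set containing no $L^2$ eigenvalue of $X$, and let $\varepsilon>0$. With probability tending to one as $N\to\infty$, every eigenfunction $u$ of $\bar X_N$ with eigenvalue $\lambda\in J$ and $\|u\|_2=1$ satisfies
\[
\min_{\sigma\in[0,1]}\mathrm{dist}\bigl(\cL(u),\,\mathrm{Law}(\sigma\Psi_\lambda)\bigr)\leq\varepsilon\,.
\]
\end{theorem}

It is a special case of the following statement, which covers several functions at once, spectral windows, and the covers themselves.

\begin{theorem}[Joint Gaussianity]\label{t2}
There are sets $\mathcal G_N$ of actions, of probability tending to one, with the following property. Take a sequence of actions in $\mathcal G_N$ with $N\to\infty$, and let $\Sigma_N=\bar X_N$ or $\Sigma_N=X_N$. Let $\lambda_1,\dots,\lambda_k>1/4$ not be $L^2$ eigenvalues of $X$, and let $\delta_N\to0$. Let $u^N_1,\dots,u^N_k$ be orthonormal functions on $\Sigma_N$, with $u_j^N$ in the spectral subspace of $\Delta$ for $[\lambda_j-\delta_N,\lambda_j+\delta_N]$.

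Then the laws $\cL(u_1^N,\dots,u_k^N)$ are tight. Every limit point is the law of a centred Gaussian field $\omega$ with
\begin{equation}\label{cov}
\E\,\omega_j(z)\,\omega_l(z')=\mathbf C_{jl}\,\varphi_{\lambda_j}(z,z')\,,
\end{equation}
where the matrix $\mathbf C$ satisfies $0\leq\mathbf C\leq1$, and $\mathbf C_{jl}=0$ if $\lambda_j\neq\lambda_l$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] In Theorem \ref{t2}, the laws converge to that of independent waves $\Psi_{\lambda_1},\dots,\Psi_{\lambda_k}$ if and only if the functions $(u_j^N)^2$ are uniformly integrable. This is the case if $\|u_j^N\|_p$ is bounded for some $p>2$.
\item[(ii)] Fix $1\leq p'<2<p<\infty$ and let $\mathsf g$ be a standard Gaussian variable. With probability tending to one, all eigenfunctions in Theorem \ref{t1} satisfy
\[
\|u\|_p\geq\|\mathsf g\|_p-\varepsilon\,,\qquad \|u\|_{p'}\leq\|\mathsf g\|_{p'}+\varepsilon\,,\qquad \|u\|_\infty\geq1/\varepsilon\,.
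\]
\end{enumerate}
\end{corollary}

\begin{remark}
Berry's conjecture predicts that $\sigma=1$ for exact eigenfunctions. We do not prove this, and we do not exclude $\sigma=0$. The number $1-\sigma^2$ is the part of the $L^2$ mass carried by a set of vanishing relative area. Our proof does not distinguish eigenfunctions from approximate eigenfunctions, and the latter include wave packets concentrated near a single point.
\end{remark}

\begin{remark}
The eigenvalues of $X$ have to be excluded in Theorem \ref{t2}, since eigenfunctions of $X$ lift to $X_N$. They are the only obstruction. At such an eigenvalue our proof shows that every limit is the sum of a randomly translated eigenfunction of $X$ and an independent multiple of the Gaussian wave; see Theorem \ref{t3}.
\end{remark}

\subsection{Outline of the proof}

We pass to a local limit $\omega$, which is a random eigenfunction on $\HH$ with a $\Gamma$-invariant law. As in \cite{BS}, we add Gaussian noise and use that a random graph does not admit too many labellings. This gives an inequality between the information carried by a vertex and by an edge of the Cayley tree of $\Gamma$. On a graph these are finite-dimensional objects, and one can analyse the case of equality. On a surface an edge is a geodesic, and the Cauchy data along a single geodesic determine the entire eigenfunction. Any discretization therefore has a dimension that diverges as its error tends to zero. The main task is to obtain a conclusion that survives this limit.

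In a first step, we describe $\omega$ by its boundary values on $\partial$, tested against functions supported on the arcs cut out by a tessellation. These amplitudes are relatives of the period functions of \cite{LZ}, and the arcs are those of the coding of \cite{BoS}. The amplitudes satisfy a linear recursion on the tree. We truncate it to dimension $\eta^{-1/30}$ with an error of order $\eta$.

In a second step, we observe the amplitudes through a Brownian noise that obeys the same recursion. The counting argument implies that observing all edges at a vertex reveals almost nothing more about the amplitude on one arc than observing the corresponding edge. Sorting the information by incoming direction is close in spirit to the use of columns of the Green function in \cite{DM}. Since $\omega$ is real, the amplitudes on one arc determine all the others. Hence the conditional expectation of $\omega$, which is a continuous martingale in the observation time, hardly depends on the place where we observe.

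In a third step, we show that the bracket of this martingale is asymptotically deterministic, so that $\omega$ is Gaussian. This use of a posterior martingale comes from stochastic localization \cite{El}. The integrand of the martingale is an equivariant eigenfunction with values in a multiple of the regular representation. We prove a rigidity statement for all such eigenfunctions, which needs no error estimate and is insensitive to the dimension. Together with the strong convergence theorem of Bordenave and Collins \cite{BC}, the same statement identifies the covariance of $\omega$. It rests on realizing a tempered representation on the boundary, an idea that we take from Kuhn and Steger \cite{KS}; see also \cite{CS}.

\medskip\noindent
{\bf Conventions.} The letter $C$ denotes constants that may depend on $X$, on the limit under consideration and on a fixed test function, but not on $N$ or $\eta$. We write $H$ for Shannon entropy, $\ent$ for differential entropy, and $\reg$ for the left regular representation of $\Gamma$.

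\section{Random covers and rigidity of covariances}

This section contains the properties of random covers that we use, and the rigidity statement.

Cutting $X$ along disjoint geodesics joining cusps gives an ideal polygon $\mathcal P$ that is a fundamental domain for $\Gamma$. Its side pairings form a free basis $S_+$ of $\Gamma$, and we set $S:=S_+\cup S_+^{-1}$. For $s\in S$ let $I_s\subset\partial$ be the arc behind the side that separates $\mathcal P$ from $s\mathcal P$. Up to endpoints we have
\begin{equation}\label{arcs}
\partial=\bigsqcup_{s\in S}I_s\,,\qquad I_s=\bigsqcup_{t\neq s^{-1}}sI_t\,.
\end{equation}

Let $\mathcal A$ be a finite set. The \emph{type} of a labelling $\ell:[N]\times S\to\mathcal A$ is the law $q$ of the family of pairs $\bigl(\ell(i,s),\ell(is,s^{-1})\bigr)_{s\in S}$, where $i$ is uniform in $[N]$. We denote by $q_s$ the law of the pair with index $s$, and put
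\[
\cB(q):=H(q)-\sum_{s\in S_+}H(q_s)\,.
\]

\begin{lemma}\label{good}
There are sets $\mathcal G_N$ of actions, of probability tending to one, such that the following hold along every sequence of actions in $\mathcal G_N$ with $N\to\infty$.
\begin{description}
\item[(A)] Every $\gamma\neq1$ has $o(N)$ fixed points.
\item[(B)] Let $\rho_N$ be the permutation representation on the functions on $[N]$ with mean zero. For every finitely supported $c:\Gamma\to\C$,
\[
\limsup_N\Bigl\|\sum_\gamma c(\gamma)\rho_N(\gamma)\Bigr\|\leq\Bigl\|\sum_\gamma c(\gamma)\,\reg(\gamma)\Bigr\|\,.
\]
\item[(C)] For every finite $\mathcal A$, the number of labellings of type $q$ is at most $\exp(N\cB(q)+o(N))$, uniformly in $q$.
\end{description}
\end{lemma}

\begin{proof}
It suffices to treat rational $c$, so there are countably many conditions. By a diagonal argument it is enough to check each of them in probability. For (A) see \cite{Ni}, and (B) is the theorem of Bordenave and Collins \cite{BC}.

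Property (C) is a standard first moment bound; compare \cite{Bow,BS}. There are at most $\me^{NH(q)}$ ways of assigning to each $i$ a family of pairs, with empirical law $q$. For such an assignment to come from a labelling, each $s\in S_+$ must map the points whose pair with index $s$ is $(a,b)$ onto the points whose pair with index $s^{-1}$ is $(b,a)$. This has probability at most
\[
\frac{1}{N!}\prod_{a,b}(Nq_s(a,b))!\leq(N+1)^{|\mathcal A|^2}\me^{-NH(q_s)}\,,
\]
independently for different $s$. The number of types is polynomial in $N$, so Markov's inequality gives the claim.
\end{proof}

A smooth function $u:X_N\to\R^k$ is the same as a family $u^{[i]}\in\Omega$, $i\in[N]$, with $u^{[i\gamma]}(z)=u^{[i]}(\gamma z)$. We call $\mu$ a \emph{limit process} if it is a weak limit of measures
\begin{equation}\label{emp}
\frac1N\sum_{i}\delta_{u^{[i]}}
\end{equation}
along a sequence of actions in $\mathcal G_N$. Such a measure is invariant under $\omega\mapsto\omega(\gamma\,\cdot)$. We write $\rho$ for the resulting representation of $\Gamma$ on $L^2(\mu)$, so that $\rho(\gamma)[\omega(z)]=\omega(\gamma z)$.

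We call an invariant probability measure \emph{tempered} if the representation on its space $L^2_0$ of functions with mean zero satisfies the norm bound in (B). Equivalently, this representation extends to the reduced $C^*$-algebra of $\Gamma$. Testing with bounded continuous functions shows that limit processes are tempered, and that weak limits of tempered measures are tempered. Tempered measures are ergodic, because $\Gamma$ is not amenable.

\subsection{Rigidity of equivariant eigenfunctions}

Let $\Omega'$ be a compact metrizable $\Gamma$-space. Recall that the reduced crossed product $C(\Omega')\rtimes_r\Gamma$ is represented on every space of the form $\cV'\otimes\ell^2(\Gamma)$. Here $\cV'$ carries a covariant representation of $(C(\Omega'),\Gamma)$, the functions act on the first factor, and $\Gamma$ acts diagonally. If $\Omega'$ is a point, the crossed product is the reduced $C^*$-algebra of $\Gamma$.

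\begin{proposition}[Rigidity]\label{rigid}
Let $\mu'$ be an ergodic invariant probability measure on $\Omega'$. Let $\cV$ carry a unital representation of $C(\Omega')\rtimes_r\Gamma$, with $\Gamma$ acting by $\rho$. For $j=1,2$ let $F_j:\HH\to\cV$ be smooth and satisfy
\[
F_j(\gamma z)=\rho(\gamma)F_j(z)\,,\qquad \Delta F_j=\lambda_jF_j\,,\qquad \int_X\|F_j\|^2<\infty\,,
\]
with $\lambda_j>1/4$. Suppose that the spectral measure on $\Omega'$ of each vector $F_j(z)$ is absolutely continuous with respect to $\mu'$. Then there is a constant $c$, equal to zero if $\lambda_1\neq\lambda_2$, such that
\[
\langle b\,F_1(z),F_2(z')\rangle=c\,\varphi_{\lambda_1}(z,z')\int b\,\dd\mu'\qquad\text{for all } b\in C(\Omega')\,.
\]
\end{proposition}

\begin{proof}
The crossed product is a subalgebra of $C(\Omega'\times\partial)\rtimes_r\Gamma$. A representation of a $C^*$-subalgebra is contained in the restriction of a representation of the whole algebra \cite[2.10.2]{Di}. We may therefore assume that $\cV$ carries a covariant representation of $C(\Omega'\times\partial)$. Replacing $\cV$ by the invariant subspace generated by the vectors $F_j(z)$, we may also assume that it is separable and that all its spectral measures on $\Omega'$ are absolutely continuous.

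We now induce to $G$. Normalize Haar measure so that $\Gamma\backslash G$ has mass one. Let $\mathcal W$ be the Hilbert space of functions $f:G\to\cV$ that satisfy $f(\gamma g)=\rho(\gamma)f(g)$ and are square integrable on $\Gamma\backslash G$. The group $G$ acts on $\mathcal W$ by right translations $R(g)$. It also acts ergodically on the probability space $(Z,\mu_Z):=\Gamma\backslash(\Omega'\times G)$. A bounded Borel function $h$ on $Z\times\partial$ acts on $\mathcal W$ as follows: $(hf)(g)$ is obtained by applying to $f(g)$ the function $(\omega,\xi)\mapsto h([\omega,g],g^{-1}\xi)$ on $\Omega'\times\partial$. This action is covariant under $G$, and its spectral measures on $Z$ are absolutely continuous with respect to $\mu_Z$.

Let $p(z,\xi)$ be the Poisson kernel, normalized by $p(o,\xi)=1$. Let $\dd\xi$ be the probability measure on $\partial$ that is invariant under the stabilizer $K$ of $o$. We say that $f\in\mathcal W$ has \emph{exponent} $r\in\R$ if
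\[
R(g)f=p(go,\cdot)^{1/2+\ii r}f\qquad\text{for all } g\in G\,.
\]
The vector $f_j(g):=F_j(go)$ is fixed by $K$ and is an eigenvector of the Laplacian. We claim that it is a sum of two vectors with exponents $\pm r_j$, where $\lambda_j=1/4+r_j^2$.

Indeed, $\partial=G/P$, where $P$ is the group of maps $z\mapsto az+b$ with $a>0$. By Mackey's imprimitivity theorem, $\mathcal W=\Ind_P^G\tau$ for a unitary representation $\tau$ of $P$, with functions on $\partial$ acting by multiplication. Write $\tau=\tau_0\oplus\tau_1$, where $\tau_0$ consists of the vectors fixed by all translations. The representation $\tau_1$ is contained in a multiple of $L^2(P)$; see \cite[Chapter 6]{Fo} for this fact and for Mackey's theorem. Hence $\Ind\,\tau_1$ is contained in a multiple of $L^2(G)$. Since $\HH$ has no $L^2$ eigenfunctions, $f_j\in\Ind\,\tau_0$. The $K$-fixed vectors of $\Ind\,\tau_0$ are identified with $\tau_0$, and the Laplacian acts on them as $1/4+\mathsf r^2$, where $\mathsf r$ is the self-adjoint generator of the dilations. Decomposing $f_j$ along the eigenspaces $\mathsf r=\pm r_j$ proves the claim.

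Next, let $f,f'$ have exponents $r,r'$, and consider the measure $m(h):=\langle hf,f'\rangle$ on $Z\times\partial$. We show that $m$ is the product of $\mu_Z$ and a measure on $\partial$. By covariance,
\begin{equation}\label{conformal}
g_*m=p(go,\cdot)^{\vartheta}\,m\,,\qquad \vartheta:=1+\ii(r-r')\,.
\end{equation}
Let $\varrho\in L^1(Z)$ be the density of the marginal of $m$ on $Z$. Averaging \eqref{conformal} over a double coset $Kg_0K$ shows that $\varrho$ is an eigenfunction of the corresponding averaging operator, with eigenvalue $\int p(g_0o,\xi)^\vartheta\,\dd\xi$. We also recall that the functions $p(z,\cdot)^\vartheta$, $z\in\HH$, span a dense subspace of $C(\partial)$. This is because none of their Fourier coefficients vanishes identically in $z$.

Suppose first that $f=f'$. Then $\varrho\geq0$ and the eigenvalue is one. Thus $\varrho$ is fixed by averaging with a probability measure of full support on $G$. By Jensen's inequality and equality of the integrals, the same is true of $\min(\varrho,L)$ for every $L$. By strict convexity of $L^2$ these truncations are $G$-invariant, so $\varrho$ is constant. Now \eqref{conformal} gives $m(b\otimes p(go,\cdot))=\varrho\int b\,\dd\mu_Z$ for all $g$ and all bounded $b$, and hence $m=\varrho\,\mu_Z\otimes\dd\xi$. The case $r=r'$ follows by polarization.

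If $r\neq r'$, then $\varrho$ is bounded, by the Cauchy--Schwarz inequality and the previous case. The averaging operator is self-adjoint on $L^2(Z)$. Its eigenvalue is not real when $g_0o\neq o$ is close to $o$, because $\vartheta(1-\vartheta)$ is not real. Hence $\varrho=0$. Then $m(b\otimes p(go,\cdot)^\vartheta)=0$ for all $g$ and $b$, so that $m=0$.

We conclude that for all $b\in L^\infty(Z)$,
\[
\langle b\,R(g)f_1,R(g')f_2\rangle=\langle R(g)f_1,R(g')f_2\rangle\int b\,\dd\mu_Z\,.
\]
Take for $b$ the $\Gamma$-periodization of the product of $b_0\in C(\Omega')$ with an approximate identity on $G$. In the limit the left-hand side becomes $\langle b_0F_1(go),F_2(g'o)\rangle$, and the integral becomes $\int b_0\,\dd\mu'$. Finally, $\langle R(g)f_1,R(g')f_2\rangle$ is a $G$-invariant kernel in $(go,g'o)$ and an eigenfunction in each variable. It is therefore a multiple of $\varphi_{\lambda_1}$, and it vanishes unless $\lambda_1=\lambda_2$.
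\end{proof}

\section{Gaussianity of limit processes}

In this section we prove the following statement, from which all our results will follow.

\begin{theorem}\label{t3}
Let $\mu$ be a limit process and $\lambda_1,\dots,\lambda_k>1/4$. Suppose that $\Delta\omega_j=\lambda_j\omega_j$ almost surely and that $\int_X\E|\omega|^2<\infty$. Then $\omega-\E\omega$ is Gaussian. Its covariance has the form \eqref{cov}, with $\mathbf C\geq0$ and $\mathbf C_{jl}=0$ for $\lambda_j\neq\lambda_l$.
\end{theorem}

The covariance is given by Proposition \ref{rigid}. We apply it with $\Omega'$ a point and $\cV=L^2_0(\mu)$ to the maps $z\mapsto\omega_j(z)-\E\omega_j(z)$, which are smooth by elliptic regularity. It remains to prove that the field is Gaussian.

Write $\lambda_j=1/4+r_j^2$ with $r_j>0$. Let $\cH:=L^2(\R;\C^k)$, regarded as a \emph{real} Hilbert space. On the $j$-th component, $G$ acts isometrically by
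\[
U(g)\phi(\xi):=|(g^{-1})'(\xi)|^{1/2+\ii r_j}\,\phi(g^{-1}\xi)\,.
\]
For $z\in\HH$ let $e_{z,j}\in\cH$ be the vector whose only nonzero component is the $j$-th one, equal to
\[
\pi^{-1/2}\Bigl(\frac{\operatorname{Im}z}{|z-\xi|^2}\Bigr)^{1/2+\ii r_j}.
\]
Then $U(g)e_{z,j}=e_{gz,j}$. The complex inner product of $e_{z,j}$ and $e_{z',j}$ is $\varphi_{\lambda_j}(z,z')$, which is real. Let $\cH_0$ be the closed real span of all $e_{z,j}$, and let $\Pi$ be the orthogonal projection onto $\cH_0$. By \eqref{cov} there is a bounded real-linear map $D$ from $\cH$ to the real-valued functions in $L^2_0(\mu)$ such that
\[
De_{z,j}=\omega_j(z)-\E\omega_j(z)\,,\qquad D=D\Pi\,,\qquad DU(\gamma)=\rho(\gamma)D\quad(\gamma\in\Gamma)\,.
\]
We have to show that $D\phi$ is Gaussian for every $\phi\in\cH_0$.

Let $\cH_s\subset\cH$ consist of the functions supported in $I_s$. Fix $g_s\in G$ mapping $(0,\infty)$ onto $I_s$, and let $\mathcal D_s:=U(g_s)\,C_c^\infty((0,\infty);\C^k)$, a dense subspace of $\cH_s$. The next lemma says that one arc is enough to recover a real eigenfunction.

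\begin{lemma}\label{dense}
For every $s\in S$, the space $\Pi\mathcal D_s$ is dense in $\cH_0$.
\end{lemma}

\begin{proof}
We may take $k=1$ and drop the index $j$. Let $\phi\in\cH_0$ be orthogonal to $\mathcal D_s$. Then $\phi$ vanishes on $I_s$, and so on some bounded open interval $I$. The function $f(z):=\int e_z\bar\phi\,\dd\xi$ is real, because $\phi\in\cH_0$. On the other hand $f(x+\ii y)=y^{1/2+\ii r}h(x,y)$, where $h$ is real-analytic in a neighbourhood of $I\times\{0\}$. Suppose that $h(x,\cdot)$ does not vanish identically for some $x\in I$. Then the argument of $f(x+\ii y)$ equals $r\log y+\mathrm{const}+o(1)$ as $y\to0$, which is impossible for a real function. So $f$ vanishes on an open set, and hence everywhere. This means that $\phi$ is orthogonal to $\cH_0$, that is, $\phi=0$.
\end{proof}

In a first step, we construct finitely many test functions on each arc that almost reproduce themselves under the subdivision \eqref{arcs}. From now on $\eta>0$ is small and
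\[
\kappa:=1/30\,,\qquad n:=\lceil\eta^{-\kappa}\rceil\,,\qquad \beta_0:=\eta^{2\kappa}\,,\qquad \beta_1:=\eta^{-3\kappa}\,.
\]

\begin{lemma}\label{test}
There are functions $\psi_{s,1},\dots,\psi_{s,n}\in\cH_s$ of norm at most one, and real $n\times n$ matrices $T_{st}$, $t\neq s^{-1}$, with the following properties.
\begin{enumerate}
\item[(i)] $Q_s:=1-\sum_{t\neq s^{-1}}T_{st}T_{st}^*\geq\eta$.
\item[(ii)] $\bigl\|\psi_{s,i}-\sum_{t\neq s^{-1}}\sum_j(T_{st})_{ij}\,U(s)\psi_{t,j}\bigr\|\leq2\eta$.
\item[(iii)] For each fixed $\phi\in\mathcal D_s$ there is $c\in\R^n$ with $|c|\leq C\eta^{-\kappa}$ and $\|\phi-\sum_ic_i\psi_{s,i}\|\leq C\eta^{1-\kappa}$.
\end{enumerate}
\end{lemma}

The proof is given in Section \ref{sec:test}. We regard $(\gamma,s)\in\Gamma\times S$ as the directed edge from $\gamma$ to $\gamma s$ in the Cayley tree, and attach to it the amplitude
\[
a_{\gamma,s}:=\bigl(DU(\gamma)\psi_{s,i}\bigr)_{i\leq n}=\rho(\gamma)a_{1,s}\in\R^n\,.
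\]

In a second step, we observe the amplitudes with noise. Let $B_{\gamma,s}(\beta)$, $\beta\geq0$, be standard Brownian motions in $\R^n$, independent of each other and of $\omega$. Define
\begin{equation}\label{noise}
W_{\gamma,s}=\sum_{t\neq s^{-1}}T_{st}W_{\gamma s,t}+Q_s^{1/2}B_{\gamma,s}\,,\qquad Y_{\gamma,s}(\beta):=\beta a_{\gamma,s}+W_{\gamma,s}(\beta)\,.
\end{equation}
The first equation is solved by iteration, and the series converges in $L^2$ by Lemma \ref{test}(i). Each $W_{\gamma,s}$ is a standard Brownian motion. It depends only on $B_{\gamma,s}$ and on the $B$'s of the directed edges that lie beyond $(\gamma,s)$ and point away from it.

We denote by $\Omega_\eta$ the probability space of $(\omega,B)$, and again by $\rho$ the action of $\Gamma$ on functions on it. This space is tempered. Indeed, $L^2_0$ of the noise is a multiple of $\reg$, and so is its tensor product with any representation.

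We shall observe an edge or a star, that is, one of the sets
\[
\Lambda_s:=\{(1,s),(s,s^{-1})\}\,,\qquad \Lambda_*:=\bigcup_{s\in S}\Lambda_s\,,
\]
or a translate of one of them. For such a set $\Lambda$, let $\cF^\Lambda_\beta$ be generated by the observations on $\Lambda$ up to time $\beta$. Let $\cI_\beta(\Lambda)$ be the mutual information between $\omega$ and $\cF^\Lambda_\beta$. The following lemma, proved in Section \ref{sec:entropy}, is the only place where property (C) is used.

\begin{lemma}\label{entropy}
For every $\beta>0$ we have $\cI_\beta(\Lambda_*)\geq\sum_{s\in S_+}\cI_\beta(\Lambda_s)$.
\end{lemma}

In suitable linear coordinates, the observation on $\Lambda$ takes the form
\[
Y^\Lambda(\beta)=\beta\alpha^\Lambda+O_\Lambda B(\beta)\,,
\]
where $O_\Lambda$ is a linear map on $\ell^2(\Gamma\times S;\R^n)$ with $O_\Lambda O_\Lambda^*=1$. For an edge no change of coordinates is needed, since the two noises are independent; thus $\alpha^{\Lambda_s}=(a_{1,s},a_{s,s^{-1}})$. For the star we keep the coordinates $Y_{1,s}$, and we replace $Y_{s,s^{-1}}$ by
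\[
Q_{s^{-1}}^{-1/2}\Bigl(Y_{s,s^{-1}}-\sum_{t\neq s}T_{s^{-1}t}Y_{1,t}\Bigr)=:\beta\theta_s+B_{s,s^{-1}}\,.
\]
Thus $\alpha^{\Lambda_*}=(a_{1,s},\theta_s)_{s\in S}$. By Lemma \ref{test},
\begin{equation}\label{source}
\E|a_{1,s}|^2\leq Cn\,,\qquad \E|\theta_s|^2\leq Cn\eta\,.
\end{equation}
Note that $Y^{\Lambda_s}=OY^{\Lambda_*}$ and $O_{\Lambda_s}=OO_{\Lambda_*}$ for a matrix $O$ with $OO^*=1$.

We recall two standard facts from filtering theory \cite{Du,LiS}. Put $\hat\alpha^\Lambda_\beta:=\E[\alpha^\Lambda|\cF^\Lambda_\beta]$. First,
\begin{equation}\label{duncan}
\cI_\beta(\Lambda)=\frac12\int_0^\beta\E|\alpha^\Lambda-\hat\alpha^\Lambda_{\beta'}|^2\,\dd\beta'\,.
\end{equation}
Second, for $\zeta\in L^2_0(\mu)$ the martingale $M^\Lambda_\beta(\zeta):=\E[\zeta|\cF^\Lambda_\beta]$ is continuous, starts at zero, and satisfies
\begin{equation}\label{filter}
\dd M^\Lambda_\beta(\zeta)=\Cov(\zeta,\alpha^\Lambda|\cF^\Lambda_\beta)\cdot(\dd Y^\Lambda-\hat\alpha^\Lambda_\beta\,\dd\beta)\,.
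\end{equation}
The last factor is the differential of a standard Brownian motion in the filtration $\cF^\Lambda$.

In order to compare different $\Lambda$, we place all integrands in one space. Set
\[
\Phi^\Lambda(\zeta):=O_\Lambda^*\,\Cov(\zeta,\alpha^\Lambda|\cF^\Lambda_\beta)\ \in\ \cV_\eta:=L^2\bigl(\Omega_\eta\times[0,\beta_1];\,\ell^2(\Gamma\times S;\C^n)\bigr)\,.
\]
This does not depend on the choice of coordinates. The bracket of $M^\Lambda(\zeta)$ at time $\beta_1$ is $\int_0^{\beta_1}|\Phi^\Lambda(\zeta)|^2\dd\beta$. In particular $\Phi^\Lambda$ is a linear contraction. The group $\Gamma$ acts on $\cV_\eta$ by $\tilde\rho:=\rho\otimes\reg$, and
\begin{equation}\label{equiv}
\Phi^{\gamma\Lambda}(\rho(\gamma)\zeta)=\tilde\rho(\gamma)\,\Phi^\Lambda(\zeta)\,.
\end{equation}

\begin{lemma}\label{local}
For every $\phi\in\cH$ and $s\in S$ we have, as $\eta\to0$,
\[
\|\Phi^{\Lambda_*}(D\phi)-\Phi^{\Lambda_s}(D\phi)\|_{\cV_\eta}\to0\,,\qquad \|M^{\Lambda_*}_{\beta_1}(D\phi)-D\phi\|_2\to0\,.
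\]
\end{lemma}

\begin{proof}
All these maps are uniformly bounded, and $D=D\Pi$. By Lemma \ref{dense} we may therefore assume that $\phi\in\mathcal D_s$. By Lemma \ref{test}(iii) there is $c$ with $|c|\leq C\eta^{-\kappa}$ such that $\zeta:=c\cdot a_{1,s}$ satisfies $\|\zeta-D\phi\|_2\to0$. We may replace $D\phi$ by $\zeta$ whenever convenient. The estimator $c\cdot Y_{1,s}(\beta_1)/\beta_1$ of $\zeta$ has mean square error $|c|^2/\beta_1\leq C\eta^\kappa$. This proves the second claim.

For the first claim, consider the interval $[0,\beta_0]$. By \eqref{source} and \eqref{duncan},\[\cI_{\beta_0}(\Lambda_*)\leq Cn\beta_0\to0\,.\] By Pinsker's inequality, $\omega$ and $\cF_{\beta_0}^{\Lambda_*}$ are asymptotically independent in total variation. Approximating the fixed variable $D\phi$ by bounded ones, we get $\|M^{\Lambda}_{\beta_0}(D\phi)\|_2\to0$ for $\Lambda=\Lambda_*,\Lambda_s$. So the interval $[0,\beta_0]$ contributes $o(1)$.

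For the remaining interval we insert \eqref{duncan} into Lemma \ref{entropy}. By invariance, the estimation error of $a_{s,s^{-1}}$ given $\cF^{\Lambda_s}$ equals that of $a_{1,s^{-1}}$ given $\cF^{\Lambda_{s^{-1}}}$. Using Pythagoras' theorem and \eqref{source}, we find
\[
\sum_{t\in S}\int_0^\beta\E\Bigl|\E[a_{1,t}|\cF_{\beta'}^{\Lambda_*}]-\E[a_{1,t}|\cF_{\beta'}^{\Lambda_t}]\Bigr|^2\dd\beta'\leq\beta\sum_{t\in S}\E|\theta_t|^2\leq C\beta n\eta\,.
\]
Hence $\delta_\beta:=M_\beta^{\Lambda_*}(\zeta)-M_\beta^{\Lambda_s}(\zeta)$ satisfies
\begin{equation}\label{delta}
\int_0^{2\beta_1}\E\,\delta_\beta^2\,\dd\beta\leq C|c|^2\beta_1n\eta\leq C\eta^{1-6\kappa}\,.
\end{equation}
By \eqref{filter}, $\delta$ is an It\^o process in the filtration $\cF^{\Lambda_*}$. Its bracket has density $|\Phi^{\Lambda_*}(\zeta)-\Phi^{\Lambda_s}(\zeta)|^2$, and its drift is
\[
d_\beta=-\Cov(\zeta,\alpha^{\Lambda_s}|\cF_\beta^{\Lambda_s})\cdot\E\bigl[\alpha^{\Lambda_s}-\hat\alpha^{\Lambda_s}_\beta\,\big|\,\cF_\beta^{\Lambda_*}\bigr]\,.
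\]
The estimation error can be written in terms of the noise alone:
\[
\alpha^\Lambda-\hat\alpha_\beta^\Lambda=-\beta^{-1}\bigl(O_\Lambda B(\beta)-\E[O_\Lambda B(\beta)|\cF_\beta^\Lambda]\bigr)\,.
\]
Its $L^p$ norm is therefore at most $C_p\sqrt{n/\beta}$, for every $p$. Since $\zeta$ is a linear function of $\alpha^\Lambda$ with norm $|c|$, all terms in It\^o's formula for $\delta^2$ on $[\beta_0,2\beta_1]$ have finite moments. On this interval,
\[
\|d_\beta\|_2\leq C|c|\,(n/\beta_0)^{3/2}\leq C\eta^{-11\kappa/2}\,.
\]
By \eqref{delta} we may choose $\beta_2\in[\beta_1,2\beta_1]$ with $\E\,\delta_{\beta_2}^2\leq C\eta^{1-6\kappa}$. Then
\[
\E\int_{\beta_0}^{\beta_1}|\Phi^{\Lambda_*}(\zeta)-\Phi^{\Lambda_s}(\zeta)|^2\dd\beta\leq\E\,\delta_{\beta_2}^2+2\int_{\beta_0}^{\beta_2}\|\delta_\beta\|_2\|d_\beta\|_2\,\dd\beta\leq C\eta^{1/2-10\kappa}\,,
\]
where we used \eqref{delta} and the Cauchy--Schwarz inequality. The right-hand side tends to zero.
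\end{proof}

In a third step, we apply the rigidity statement to the integrand.

\begin{proof}[Proof of Theorem \ref{t3}]
Abbreviate $\Phi_\eta\phi:=\Phi^{\Lambda_*}(D\phi)$. Let $\phi\in\cH$ and $s\in S$. We use Lemma \ref{local}, then \eqref{equiv} together with $s\Lambda_{s^{-1}}=\Lambda_s$, and then Lemma \ref{local} again. This gives
\begin{equation}\label{intertwine}
\tilde\rho(s)\Phi_\eta\phi=\tilde\rho(s)\Phi^{\Lambda_{s^{-1}}}(D\phi)+o(1)=\Phi^{\Lambda_s}(DU(s)\phi)+o(1)=\Phi_\eta U(s)\phi+o(1)
\end{equation}
in the norm of $\cV_\eta$.

Let $A_\eta(\phi):=\int_0^{\beta_1}|\Phi_\eta\phi|^2\dd\beta$ be the bracket of $M^{\Lambda_*}(D\phi)$ at time $\beta_1$. For fixed $\phi$, these variables are uniformly integrable in $\eta$. To see this, split $D\phi$ into a bounded part and a part with small $L^2$ norm. The bracket of the first part is bounded in $L^2$ by the Burkholder--Davis--Gundy inequality, and the bracket of the second part has small mean.

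Now fix a finite real linear combination $\phi_0$ of the vectors $e_{z,j}$. We let $\eta\to0$ along a sequence, and take limits along a free ultrafilter. Let $\Omega':=[0,\infty]^\Gamma$. The family $(\rho(\gamma)A_\eta(\phi_0))_{\gamma\in\Gamma}$ defines an equivariant map $\Omega_\eta\to\Omega'$. Its law converges to an invariant measure $\mu'$, which is tempered and hence ergodic. Through this map $C(\Omega')$ acts on $\cV_\eta$ by multiplication. Since $\cV_\eta$ has $\ell^2(\Gamma)$ as a tensor factor, we obtain a representation of $C(\Omega')\rtimes_r\Gamma$ on each $\cV_\eta$, and therefore on their Hilbert space ultraproduct $\cV$.

The maps $\Phi_\eta$ define a bounded real-linear map $\Phi:\cH\to\cV$, which is $\Gamma$-equivariant by \eqref{intertwine}. Thus $z\mapsto\Phi e_{z,j}$ is a bounded smooth equivariant eigenfunction. The spectral measure of $\Phi e_{z,j}$ on $\Omega'$ is the limit of the images of the probability measures of $\Omega_\eta$, weighted by $A_\eta(e_{z,j})$. By uniform integrability it is absolutely continuous with respect to $\mu'$. Proposition \ref{rigid} therefore gives
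\[
\langle b\,\Phi\phi_0,\Phi\phi_0\rangle=v\int b\,\dd\mu'\,,\qquad v:=\|\Phi\phi_0\|^2\,.
\]
Let $A$ be the coordinate of $\Omega'$ at the identity. By uniform integrability again, the left-hand side equals $\int bA\,\dd\mu'$. As $b$ is arbitrary, $A=v$ almost surely.

Along a subsequence, the bracket $A_\eta(\phi_0)$ thus converges in probability to the constant $v$. By the central limit theorem for continuous martingales, $M^{\Lambda_*}_{\beta_1}(D\phi_0)$ converges in law to a centred Gaussian of variance $v$. By Lemma \ref{local} it also converges to $D\phi_0$. Hence every finite linear combination of the variables $\omega_j(z)-\E\omega_j(z)$ is Gaussian.
\end{proof}

\subsection{Test functions: proof of Lemma \ref{test}}\label{sec:test}

For $\phi\in\cH_s$ put $\tilde\phi:=U(g_s)^{-1}\phi$ and $f_\phi(\tau):=\me^{\tau/2}\tilde\phi(\me^\tau)$, and define
\[
\|\phi\|_*^2:=\sum_{l=0}^{61}\int_\R|f_\phi^{(l)}(\tau)|^2\,\me^{2\kappa|\tau|}\,\dd\tau\ \geq\ \|\phi\|^2\,.
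\]
The $j$-th singular value of the embedding of this norm into $L^2$ is $O(j^{-60})$. This follows by approximating $f_\phi$ on $|\tau|\leq(\log j)^2$ by piecewise polynomials of degree $60$ on a mesh of size $C(\log j)^2/j$, and by zero elsewhere.

For $t\neq s^{-1}$ define $\Res_t:\cH_s\to\cH_t$ by $\Res_t\phi:=\mathbf 1_{I_t}U(s)^{-1}\phi$. By \eqref{arcs} we have the orthogonal decomposition
\begin{equation}\label{refine}
\phi=\sum_{t\neq s^{-1}}U(s)\Res_t\phi\,.
\end{equation}
A \emph{path of length $m$} is a sequence $x=(s_0,\dots,s_m)$ with $s_0=s$ and $s_{l+1}\neq s_l^{-1}$. We write $\Res_x:=\Res_{s_m}\cdots\Res_{s_1}$. We claim that for $\phi\in\mathcal D_s$,
\begin{equation}\label{distortion}
\sum_{|x|=m}\|\Res_x\phi\|_*^2\leq C(m+1)^{2\kappa}\,.
\end{equation}

To prove this we may take $k=1$. The element $g_x:=g_{s_0}^{-1}s_0\cdots s_{m-1}g_{s_m}$ maps $(0,\infty)$ into itself, so it is given by a matrix $\bigl(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\bigr)$ with nonnegative entries and determinant one. Put $p:=a+c$ and $q:=b+d$. Then
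\[
\widetilde{\Res_x\phi}(\xi)=(c\xi+d)^{-1-2\ii r}\,\tilde\phi(g_x\xi)=(p\xi+q)^{-1-2\ii r}\,\hat\phi\Bigl(\frac{a\xi+b}{p\xi+q}\Bigr)\,,
\]
where $\hat\phi(y):=(1-y)^{-1-2\ii r}\tilde\phi(y/(1-y))$ belongs to $C_c^\infty(0,1)$. For $l\geq1$, the functions obtained by applying $(\xi\partial_\xi)^l$ to $\log(p\xi+q)$ and to $(a\xi+b)/(p\xi+q)$ are bounded uniformly in $x$. Hence
\[
\|\Res_x\phi\|_*^2\leq C\int_\R\frac{\me^{\tau+2\kappa|\tau|}}{(p\me^\tau+q)^2}\,\dd\tau\leq\frac C{pq}\,\max\Bigl(\frac pq,\frac qp\Bigr)^{2\kappa}\,.
\]
The numbers $1/(pq)$ are the lengths of the intervals $(b/q,a/p)$. For $|x|=m$ these intervals partition $(0,1)$. It therefore suffices to show that $\max(p/q,q/p)\leq C(m+1)$.

The ratio $q/p$ is comparable to $|g_x^{-1}\ii|$. Consider the tessellation by the polygons $g_{s_m}^{-1}\gamma\mathcal P$, $\gamma\in\Gamma$. It has the imaginary axis as a side, and $0$ and $\infty$ as cusps. The point $g_x^{-1}\ii$ lies in a tile that is reached from the imaginary axis by crossing at most $m+1$ sides. The sides ending at $\infty$ form a periodic family of vertical lines, so $|\operatorname{Re}g_x^{-1}\ii|\leq C(m+1)$. Moreover $\operatorname{Im}g_x^{-1}\ii\leq C$, since this point lies in one of finitely many orbits of lattices with a cusp at $\infty$. Thus $|g_x^{-1}\ii|\leq C(m+1)$. The same argument at the cusp $0$ bounds the reciprocal. This proves \eqref{distortion}.

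We now define a norm on which the restriction maps are almost contractive:
\[
\|\phi\|_\eta^2:=\eta\sum_{m\geq0}(1-\eta)^m\sum_{|x|=m}\|\Res_x\phi\|_*^2\,.
\]
Let $\mathcal E_s\subset\cH_s$ be the real Hilbert space on which it is finite. From the definition, \eqref{refine} and \eqref{distortion} we get
\begin{gather*}
\|\phi\|_\eta\geq\|\phi\|\,,\qquad \|\phi\|_\eta\geq\eta^{1/2}\|\phi\|_*\,,\qquad (1-\eta)\sum_t\|\Res_t\phi\|_\eta^2\leq\|\phi\|_\eta^2\,,\\
\|\phi\|_\eta\leq C\eta^{-\kappa}\quad\text{for fixed }\phi\in\mathcal D_s\,.
\end{gather*}
Let $\psi_{s,1},\dots,\psi_{s,n}$ be the first $n$ singular vectors of the embedding $\mathcal E_s\to\cH_s$, orthonormal in $\mathcal E_s$. Let $\Pi_s$ be the orthogonal projection of $\mathcal E_s$ onto their span. For small $\eta$,
\begin{equation}\label{trunc}
\|\phi-\Pi_s\phi\|\leq C\eta^{-1/2}n^{-60}\|\phi\|_\eta\leq\eta\|\phi\|_\eta\,,
\end{equation}
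which gives (iii). Define $T_{st}$ by
\[
\sum_j(T_{st})_{ij}\psi_{t,j}:=(1-\eta)\,\Pi_t\Res_t\psi_{s,i}\,.
\]
For $c\in\R^n$ and $\psi=\sum_ic_i\psi_{s,i}$ we have
\[
\sum_t|T_{st}^*c|^2\leq(1-\eta)^2\sum_t\|\Res_t\psi\|_\eta^2\leq(1-\eta)|c|^2\,,
\]
which is (i). By \eqref{refine}, the difference in (ii) equals
\[
\eta\psi_{s,i}+(1-\eta)\sum_tU(s)(1-\Pi_t)\Res_t\psi_{s,i}\,.
\]
The terms of the last sum are orthogonal, so (ii) follows from \eqref{trunc}. \qed

\subsection{Entropy comparison: proof of Lemma \ref{entropy}}\label{sec:entropy}

In this proof $\eta$ and $\beta$ are fixed, and constants may depend on them. Put $w:=W(\beta)/\sqrt\beta$ and $y:=\sqrt\beta\,a+w$. The observation at time $\beta$ is a sufficient statistic for the observed path, so $\cI_\beta(\Lambda)=\ent(y_\Lambda)-\ent(w_\Lambda)$. We thus have to show that
\begin{equation}\label{bethe}
\ent(y_{\Lambda_*})-\sum_{s\in S_+}\ent(y_{\Lambda_s})\ \geq\ \ent(w_{\Lambda_*})-\sum_{s\in S_+}\ent(w_{\Lambda_s})=:\ent_0\,.
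\end{equation}
The change of coordinates preceding \eqref{source} gives
\[
\ent_0=\frac{|S|n}2\log(2\pi\me)+\frac12\sum_{s\in S}\log\det Q_s\,.
\]
We prove \eqref{bethe} for arbitrary $a_{1,s}\in L^2(\mu;\R^n)$, with $a_{\gamma,s}=\rho(\gamma)a_{1,s}$. The entropies are continuous under $L^2$ convergence of $a$, because the densities are uniformly bounded, converge pointwise, and have bounded second moments. So we may assume that the $a_{1,s}$ are bounded continuous functions on $\Omega$.

We first construct a version of the noise on the finite graph, with entropy $\ent_0$ per vertex. Let $\cT$ be the operator on $\ell^2(\Gamma\times S;\R^n)$ given by
\[
(\cT f)_{\gamma,s}=\sum_{t\neq s^{-1}}T_{st}f_{\gamma s,t}\,,
\]
and let $Q$ be block diagonal with blocks $Q_s$. The operator $\cT^m$ is an $|S|n\times|S|n$ matrix of convolution operators. Their kernels are supported on words of length $m$ and, by Lemma \ref{test}(i), have $\ell^2$ norm at most $(1-\eta)^{m/2}$. Haagerup's inequality \cite{Ha} bounds the norm of such a convolution by $m+1$ times the $\ell^2$ norm of its kernel. Hence $\cT$ has spectral radius less than one. The covariance of $w$ is $\cK^{-1}$, where
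\[
\cK:=(1-\cT)^*Q^{-1}(1-\cT)\geq c_0
\]
for some $c_0>0$.

Let $\mathrm{tr}$ denote the trace per vertex of a $\Gamma$-invariant operator. We have $\mathrm{tr}\,\cT^m=0$ for $m\geq1$. For $x\in[0,1]$ this implies
\[
\frac{\dd}{\dd x}\,\mathrm{tr}\log\bigl((1-x\cT)^*Q^{-1}(1-x\cT)\bigr)=-2\,\mathrm{tr}\bigl(\cT(1-x\cT)^{-1}\bigr)=0\,,
\]
so that $\mathrm{tr}\log\cK=-\sum_s\log\det Q_s$.

The operator $\cK$ has finite range, and the same formula defines a matrix $\cK_N$ on $\ell^2([N]\times S;\R^n)$. Let $w^N$ be a centred Gaussian vector with covariance $\max(\cK_N,c_0)^{-1}$. By property (A) and polynomial approximation, the entries of a continuous function of $\cK_N$ near all but $o(N)$ vertices converge to those of the same function of $\cK$. Hence the law of $w^N$ on the star of most vertices converges to that of $w_{\Lambda_*}$, and
\begin{equation}\label{lower}
\ent(w^N)=N\ent_0+o(N)\,.
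\end{equation}

Let $u^{[i]}$ be the functions in \eqref{emp} that define $\mu$, and set
\[
y^N_{i,s}:=\sqrt\beta\,a_{1,s}(u^{[i]})+w^N_{i,s}\,.
\]
The first term is deterministic, so $\ent(y^N)=\ent(w^N)$. The empirical law of $y^N$ on stars converges in probability to the law of $y_{\Lambda_*}$. Indeed, its mean converges, and its integral against a Lipschitz function has variance $O(1/N)$ by the Gaussian Poincar\'e inequality.

Partition $\R^n$ into the cubes of a grid of mesh $\delta$ that lie in $[-L,L]^n$, together with one remaining cell. Let $\ell$ be the labelling that records the cells of $y^N$, and let $q^{\delta,L}$ be the law of the cells of $y_{\Lambda_*}$. The type of $\ell$ converges in probability to $q^{\delta,L}$, and there are polynomially many types. Property (C) therefore gives
\[
H(\ell)\leq N\cB(q^{\delta,L})+o(N)\,.
\]
The entropy $\ent(y^N)$ is at most $H(\ell)$ plus the sum of the conditional entropies of the $y^N_{i,s}$ given their cells. A cube contributes at most $n\log\delta$. If the remaining cell has probability $p$, then its total contribution is at most $Cp\log(C/p)$, by the bound on second moments. Since $p\leq C/L^2$, we obtain from \eqref{lower}
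\[
\ent_0\leq\cB(q^{\delta,L})+|S|n\log\delta+o_{L\to\infty}(1)\,.
\]
We let $L\to\infty$ and then $\delta\to0$. For a vector in $\R^m$ with a bounded continuous density and a finite second moment, the entropy of its discretization plus $m\log\delta$ converges to its differential entropy. The star has dimension $2|S|n$, and the edges $\Lambda_s$, $s\in S_+$, have total dimension $|S|n$. So the terms $\log\delta$ cancel, and we obtain \eqref{bethe}. \qed

\section{Closed surfaces: proof of Theorems \ref{t1} and \ref{t2}}\label{sec:closed}

Throughout this section we work along a sequence of actions in $\mathcal G_N$. We first compare $X_N$ with $\bar X_N$.

By (B) and the non-amenability of $\Gamma$, the surface $X_N$ is connected for large $N$. Its cusps correspond to the cycles of finitely many nontrivial elements of $\Gamma$. By (A), applied to the powers of these elements, the number $p_N$ of cusps is $o(N)$. Hence $\bar X_N$ has Euler characteristic $N\chi(X)+o(N)$, and the Gauss--Bonnet theorem gives
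\[
\operatorname{area}(X_N)-\operatorname{area}(\bar X_N)=2\pi p_N=o(N)\,.
\]
Let $\Theta$ be the ratio of the metric of $\bar X_N$ to that of $X_N$. By the Schwarz--Pick lemma $\Theta\leq1$, and we have just seen that its average over $X_N$ tends to one. Thus $\Theta\to1$ in probability at a uniformly random point of $X_N$.

\begin{lemma}\label{compare}
Let $u^N:\bar X_N\to\R^k$ be smooth. If $\cL(u^N)$ converges, then the local laws of the restrictions of $u^N$ to the hyperbolic surfaces $X_N$ converge to the same limit.
\end{lemma}

\begin{proof}
A uniformly random unit tangent vector of $X_N$ becomes, after rescaling, a unit tangent vector of $\bar X_N$ whose law is within $o(1)$ of uniform in total variation. Let $\iota:\HH\to X_N$ and $\bar\iota:\HH\to\bar X_N$ be the associated covering maps. Then $\iota=\bar\iota\circ f$ for a holomorphic map $f:\HH\to\HH$ with $f(o)=o$ and $f'(o)=\Theta(\iota(o))^{1/2}$. Thus $f'(o)\to1$ in probability. By Montel's theorem and the equality case of the Schwarz lemma, $f$ converges in probability to the identity, locally uniformly with all derivatives. The claim follows from $u^N\circ\iota=(u^N\circ\bar\iota)\circ f$.
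\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $u^N=(u_1^N,\dots,u_k^N)$, and let $\iota:\HH\to\Sigma_N$ be the random local isometry. For every $z$, the point $\iota(z)$ is uniformly distributed. Hence for all $m\geq0$ and $z\in\HH$,
\[
\E|\Delta^m(u_j^N\circ\iota)(z)|^2\leq C^m\,,\qquad \E|(\Delta-\lambda_j)(u_j^N\circ\iota)(z)|^2\leq\delta_N^2\,.
\]
By elliptic regularity the laws $\cL(u^N)$ are tight. Pass to a subsequence along which they converge to some $\nu$. Under $\nu$ we have $\Delta\omega_j=\lambda_j\omega_j$. By orthonormality and Fatou's lemma,
\begin{equation}\label{fatou}
\E_\nu\,(c\cdot\omega(o))^2\leq|c|^2\qquad\text{for } c\in\R^k\,.
\end{equation}

By Lemma \ref{compare}, $\nu$ is in both cases the limit of the local laws of $u^N$ on $X_N$. These are the laws of $u^{[i]}(g\,\cdot)$, where $i$ is uniform in $[N]$ and $g$ is an independent Haar-distributed element of a fundamental domain for $\Gamma\backslash G$. The law of $g$ does not depend on $N$, so the measures \eqref{emp} are tight as well. Along a further subsequence they converge to a limit process $\mu$. Then $\nu$ is the law of $\omega(g\,\cdot)$, where $\omega$ has law $\mu$ and is independent of $g$.

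It follows that $\mu$ satisfies the hypotheses of Theorem \ref{t3}; the integrability condition comes from \eqref{fatou}. The mean $\E_\mu\omega_j$ is a $\Gamma$-invariant eigenfunction that is square integrable on $X$. It vanishes because $\lambda_j$ is not an eigenvalue of $X$. So $\mu$ is a centred Gaussian measure with covariance \eqref{cov}. In particular it is $G$-invariant, and $\nu=\mu$. Finally, \eqref{fatou} gives $\mathbf C\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
If the conclusion failed for some action in $\mathcal G_N$ for infinitely many $N$, we could choose offending eigenfunctions whose eigenvalues converge in $J$. Since the law of $\Psi_\lambda$ is continuous in $\lambda$, this would contradict Theorem \ref{t2} with $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If the squares are uniformly integrable, then second moments pass to the limit, so $\mathbf C=1$ for every limit point. Conversely, convergence in law together with convergence of the second moments implies uniform integrability of the squares. This proves (i).

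For (ii) we argue by contradiction along a subsequence, as in the previous proof. So suppose that $\cL(u^N)$ converges to the law of $\sigma\Psi_\lambda$. The functions $|u^N|^{p'}$ are uniformly integrable, whence $\|u^N\|_{p'}\to\sigma\|\mathsf g\|_{p'}\leq\|\mathsf g\|_{p'}$. If $\|u^N\|_p$ stays bounded, then $\sigma=1$ by (i), and Fatou's lemma gives $\liminf\|u^N\|_p\geq\|\mathsf g\|_p$. The bound on $\|u\|_\infty$ follows because $\|\mathsf g\|_p\to\infty$ as $p\to\infty$.
\end{proof}

\end{document}
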